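\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\calD}{\mathcal{D}}
\newcommand{\yesd}{\mathcal{YES}}
\newcommand{\nod}{\mathcal{NO}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\piv}{\mathrm{piv}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\lift}[1]{\langle #1\rangle}

\begin{document}

\title{Tight Bounds for the Distribution-Free Testing\\ of Juntas in Few Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

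\begin{abstract}
We determine how many rounds of adaptivity are needed for the distribution-free testing of juntas. Given black-box access to $f:\{0,1\}^n\to\{0,1\}$ and samples from an unknown distribution $\calD$, we give an $r$-round algorithm that tests whether $f$ is a $k$-junta or $\epsilon$-far from $k$-juntas under $\calD$ with $2^{O(k/r^3)}\cdot\poly(k/\epsilon)$ queries. Earlier testers with $\poly(k/\epsilon)$ queries use $\Omega(k)$ rounds. We also prove that every $r$-round algorithm needs $\Omega(2^{ck/r^3}/r)$ queries when $\epsilon=1/3$, for a constant $c>0$. A superpolynomial lower bound was previously known only for $r=1$. Hence $\Theta((k/\log k)^{1/3})$ rounds are necessary and sufficient for polynomial query complexity, which settles a question of Bshouty (2019). The bounds agree even in the leading constant of the exponent: for $1\ll r\ll(k/\log k)^{1/3}$, the query complexity is $\exp((\pi^2/16+o(1))k/r^3)$. The algorithm extends to small decision trees, formulas and branching programs, and the lower bound extends to classes larger than juntas.
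\end{abstract}

\section{Introduction}

A property tester inspects a function at a few points and decides whether it belongs to a given class or is far from all its members \cite{RS96,GGR98}. In the standard model, distance is measured under the uniform distribution. In the \emph{distribution-free} model of Goldreich, Goldwasser and Ron \cite{GGR98}, it is measured under an unknown distribution $\calD$, from which the tester may draw samples. This model is the testing counterpart of PAC learning with membership queries, and has been studied in \cite{HK07,GS09,DR11,CX16,LCSSX18,Bsh19,BHK25}, among other works.

This paper concerns \emph{$k$-juntas}, the functions $f:\{0,1\}^n\to\{0,1\}$ that depend on at most $k$ variables. Under the uniform distribution, adaptivity matters little for testing them \cite{FKRSS04}. For constant $\epsilon$, the query complexity is $\Theta(k\log k)$ with adaptivity \cite{Bla09,Sag18} and $\tilde\Theta(k^{3/2})$ without it \cite{Bla08,CSTWX17}. In the distribution-free model the gap is exponential. Liu, Chen, Servedio, Sheng and Xie \cite{LCSSX18} gave an adaptive tester with $\tilde O(k^2)/\epsilon$ queries, which Bshouty \cite{Bsh19} improved to $\tilde O(k/\epsilon)$. They also showed that non-adaptive testers need $\Omega(2^{k/3})$ queries; their argument gives $(2-o(1))^{k/2}$ when $k=o(n)$ \cite{Bsh20note}. A non-adaptive tester with $2^{O(k)}/\epsilon$ queries follows from \cite{HK07,AW12}, as noted in \cite{LCSSX18}.

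Between these extremes lie the testers that make their queries in $r$ batches, or \emph{rounds} \cite{CG18}. Bshouty \cite[Section 4]{Bsh19} asked how many rounds are needed to reach $\poly(k/\epsilon)$ queries, and whether $O(1)$ rounds are enough. The testers of \cite{LCSSX18,Bsh19} locate relevant variables one after another, and so take $\Omega(k)$ rounds. To our knowledge, no superpolynomial lower bound was known even for two rounds. We answer both questions. Our first result is an algorithm.

\begin{theorem}\label{thm:upper}
For every $\xi>0$ there is a constant $C$ such that, for all $C\le r\le k$, all $n$ and all $\epsilon\in(0,1]$, there is an $r$-round distribution-free testing algorithm for $k$-juntas with query complexity at most
$$
\exp\left((1+\xi)\cdot\frac{\pi^2}{16}\cdot\frac{k}{r^3}\right)\cdot(k/\epsilon)^C .
$$
\end{theorem}

Our second result is a matching lower bound. It allows two-sided error.

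\begin{theorem}\label{thm:lower}
For every $\xi>0$ there is a constant $C$ such that, for all $C\le r\le k$ and $n\ge Ck$, every $r$-round distribution-free testing algorithm for $k$-juntas with $\epsilon=1/3$ has query complexity at least
$$
\frac{1}{Cr}\cdot\exp\left((1-\xi)\cdot\frac{\pi^2}{16}\cdot\frac{k}{r^3}\right).
$$
\end{theorem}

For $\epsilon=1/3$ and $n/k\to\infty$, the two exponents agree up to a factor $1+o(1)$ whenever $r\to\infty$ and $r=o((k/\log k)^{1/3})$. Up to a constant factor in the exponent, the restriction $r\ge C$ can be dropped. Indeed, take $\xi=1/2$. For $r<C$, the upper bound is given by the non-adaptive tester above, and the lower bound follows by viewing the algorithm as one with $\lceil C\rceil$ rounds. This gives the following.

\begin{corollary}\label{cor:main}
There are constants $c,C>0$ such that the following holds for $1\le r\le k$ and $n\ge Ck$. In $r$ rounds, $2^{O(k/r^3)}\cdot\poly(k/\epsilon)$ queries suffice for the distribution-free testing of $k$-juntas, and $\Omega(2^{ck/r^3}/r)$ queries are necessary when $\epsilon=1/3$. In particular, $\Theta((k/\log k)^{1/3})$ rounds are necessary and sufficient for query complexity $\poly(k/\epsilon)$, and every $O(1)$-round tester needs $2^{\Omega(k)}$ queries.
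\end{corollary}

Our algorithm has two-sided error, and we do not determine the leading constant of the exponent for a fixed small $r$, such as $r=1$.

Both bounds carry over to other classes. First, the algorithm extends to subclasses of juntas, for which adaptive testers were given in \cite{DLM07,Bsh20}. Call a class \emph{closed} if it is closed under permuting variables, negating variables, and fixing variables to constants. Write $\fC_k$ for the set of members of $\fC$ that depend only on $x_1,\dots,x_k$.

\begin{theorem}\label{thm:upperext}
Let $n\ge k$. Theorem \ref{thm:upper} holds for every nonempty closed class $\fC$ of $k$-juntas, with the query complexity multiplied by $\log_2(2|\fC_k|)$. In particular, decision trees, formulas and branching programs of size at most $s$ have distribution-free testers with $\poly(s/\epsilon)$ queries and $O((s/\log s)^{1/3})$ rounds.
\end{theorem}

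Second, the lower bound survives a much stronger promise on the functions to be rejected.

\begin{theorem}\label{thm:lowerext}
Let $\fC$ be any class that contains the $k$-juntas and has $\ln|\fC|\le e^{n/C}$. Theorem \ref{thm:lower} holds even for algorithms that only have to accept $k$-juntas and reject functions that are $(1/3)$-far from $\fC$.
\end{theorem}

The lower bound proof adapts the simulation argument by which Chen and Xie \cite{CX16} obtained a tight lower bound for the distribution-free testing of conjunctions. We outline both proofs next, and say which ingredients come from earlier work.

\subsection{The Lower Bound Approach}

Glasner and Servedio \cite{GS09} and Chen and Xie \cite{CX16} prove their lower bounds by simulating a tester without its black-box oracle. In the construction of \cite{CX16}, the simulation can fail on a ``special'' query, one that changes many coordinates in some hidden blocks and few in others. A tester that cannot tell the blocks apart is unlikely to make such a query. We chain $r$ obstacles of a similar kind, so that a tester can overcome only one per round.

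As in \cite{LCSSX18}, the distribution $\calD$ is uniform over a random set of randomly labelled points. We also choose $r$ hidden lists $J_1,\dots,J_r$ of $t\approx k/r$ random coordinates, and thresholds $p_1<\dots<p_{r+1}<1/2$ with gaps of order $1/r$. In a yes-instance, $f(x)=1$ when there is a positive point $y$ such that, for every $i\le r$, $x$ differs from $y$ on at most a $p_i$ fraction of $J_i$. This is a $k$-junta. A no-instance also requires $x$ to differ from $y$ on at most a $p_{r+1}$ fraction of \emph{all} coordinates. This last check lets the no-instance have so many points that no junta fits their labels. Hidden parts with increasing thresholds go back to the lower bound of Karp, Upfal and Wigderson \cite{KUW88} for finding a matroid basis in parallel.

Suppose that before round $i$ the tester knows only $J_1,\dots,J_{i-1}$. A query then changes about the same fraction of each of $J_i,\dots,J_r$, and of $[n]$. It passes check $i$ and fails a later check with probability only $\exp(-\Omega(t/r^2))=\exp(-\Omega(k/r^3))$. So round $i$ can be answered from $J_1,\dots,J_i$ alone, and the last check is never noticed.

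\subsection{The Approach of Our Algorithm}

Assume for now that variables can be handled individually, that $\epsilon$ is constant, and that a round may use about $q$ queries. We want to turn a sample $y\sim\calD$ into a string $x$ with $f(x)=f(y)$, using only $k$ bits of $y$ and independent randomness. If this usually succeeds, then $f$ is close to a $k$-junta.

The hard instance suggests raising the noise gradually. Start from $y$ and flip each variable with a probability that grows from $0$ to $1/2$. The value of $f$ can change along the way only at a variable that is \emph{pivotal}, meaning that flipping it changes $f$. In each round we look for pivotal variables and \emph{freeze} the noise rate of those we find. The other variables move on. Once they reach rate $1/2$, they carry no information about $y$.

The difficulty is that freezing changes the distribution. A round has tested the first of the following two kinds of strings, while we need a guarantee for the second.
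\begin{itemize}
\item[] \textbf{Blind strings.} All variables unknown at the start of the round have the same rate $p+\delta$.
\item[] \textbf{Planted strings.} The $t$ variables found in this round stay at rate $p$, and the remaining unknown variables have rate $p+\delta$.
\end{itemize}
One could wait for the extra noise to miss all $t$ variables, which happens with probability $e^{-\Theta(\delta t)}$. This permits steps of size $\delta\approx(\log q)/t$ and leads to about $\sqrt{k/\log q}$ rounds.

Our next step resembles an argument of Chen and Xie \cite{CX16}. They improved the $\tilde O(\sqrt n)$-query conjunction tester of Dolev and Ron \cite{DR11} to $\tilde O(n^{1/3})$ by comparing a blind random query with one in which a relevant index has been planted. The planted queries make up a noticeable part of the blind distribution, so what almost never happens on blind queries is also rare on planted ones. In our setting the likelihood ratio between the two kinds of strings is typically $e^{O(\delta^2t)}$. Therefore a variable that was never pivotal on $q$ blind strings is rarely pivotal on planted strings, as long as $\delta\lesssim\sqrt{(\log q)/t}$. If the rounds find $t_1,\dots,t_r$ variables, with $\sum_i t_i\le k$, the total progress is
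$$
\sum_{i}\sqrt{(\log q)/t_i}\ \ge\ r^{3/2}\sqrt{(\log q)/k}.
$$
This is of constant order once $\log q\approx k/r^3$. Reweighting one batch of random queries to cover nearby distributions is also a known device in parallel convex optimization \cite{CJJ23}.

Two refinements give the exact constant. We write a noise rate as $\sin^2\phi$, so that $\phi$ has to travel a distance of $\pi/4$. We also plant two sets in each round's blind strings: the variables found in that round, and those found in the \emph{next} one. The latter can then be frozen slightly ahead of the rest. To remove the dependence on $n$, we use random blocks of variables \cite{FKRSS04,Bla09} and read one bit from each block in two final rounds, much as in \cite{LCSSX18,Bsh19}.

\medskip
\noindent\textbf{Organization.} Section \ref{sec:pre} fixes the model and notation. Section \ref{sec:upper} gives the algorithm and Section \ref{sec:lower} the lower bound. Sections \ref{sec:upperext} and \ref{sec:lowerext} prove the two extensions.

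\section{Preliminaries}\label{sec:pre}

For $f,g:\{0,1\}^n\to\{0,1\}$ and a distribution $\calD$ on $\{0,1\}^n$, let $\dist_\calD(f,g)=\Pr_{y\sim\calD}[f(y)\ne g(y)]$. The function $f$ is \emph{$\epsilon$-far} from a class $\fC$ under $\calD$ if $\dist_\calD(f,g)\ge\epsilon$ for all $g\in\fC$.

\begin{definition}
An \emph{$r$-round algorithm} on input $(f,\calD)$ first receives independent labelled samples $(y,f(y))$ with $y\sim\calD$. It then queries $f$ in at most $r$ batches. Each batch may depend on the samples, on the algorithm's randomness, and on the answers to earlier batches. Its \emph{query complexity} is the worst-case total number of samples and queries.

It is a \emph{distribution-free testing algorithm} for $\fC$ with parameter $\epsilon$ if, for every $(f,\calD)$, it accepts with probability at least $2/3$ when $f\in\fC$, and rejects with probability at least $2/3$ when $f$ is $\epsilon$-far from $\fC$ under $\calD$.
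\end{definition}

The case $r=1$ is the non-adaptive model of \cite{LCSSX18}. A \emph{fresh} sample is one that the algorithm has not used yet. We write $[n]=\{1,\dots,n\}$, $x_B$ for the restriction of $x$ to $B\subseteq[n]$, and $\oplus$ for bitwise XOR. We need the following special case of the junta tester of Fischer, Kindler, Ron, Safra and Samorodnitsky.

\begin{fact}[\cite{FKRSS04}]\label{fact:one}
There is a non-adaptive algorithm with $O(1)$ queries that always accepts a $1$-junta, and rejects with probability at least $2/3$ every function that is $(1/10)$-far from $1$-juntas under the uniform distribution.
\end{fact}

We also use the Chernoff--Hoeffding bounds. Let $X$ be the average of $t$ independent bits with mean $\gamma$. Then $\Pr[X\le u]$ for $u\le\gamma$, and $\Pr[X\ge u]$ for $u\ge\gamma$, are at most $e^{-t\,\KL(u\|\gamma)}$, where
\begin{equation}\label{eq:kl}
\KL(u\|\gamma)=\int_\gamma^u\frac{u-z}{z(1-z)}\,dz\ \ge\ 2(u-\gamma)^2 .
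\end{equation}
Moreover, $\Pr[X\le\gamma/2]\le e^{-t\gamma/8}$. Finally, we use the identity $\sin^2a-\sin^2c=\sin(a-c)\sin(a+c)$, and the inequality $\sin(sa)\ge s\sin a$ for $s\in[0,1]$ and $a\in[0,\pi]$.

\section{Upper Bound: Proof of Theorem \ref{thm:upper}}\label{sec:upper}

Fix $\eta\in(0,1/20]$ with $(1+6\eta)(1-\eta)^{-3}\le1+\xi$. Throughout this section $r\le k$, and $r$ is large enough in terms of $\eta$ that
\begin{equation}\label{eq:rlarge}
r-3-\eta^{-1}\ln(4r^{3/2})\ \ge\ (1-\eta)r .
\end{equation}

\subsection{Blocks, Schedules, and Pivotal Blocks}

Let $B_1,\dots,B_m$ be a partition of $[n]$ into possibly empty \emph{blocks}. We identify a block with its index $b\in[m]$. For $e\in\{0,1\}^m$, let $\lift{e}\in\{0,1\}^n$ be the string that equals $e_b$ on every coordinate of $B_b$. Let $x^{(b)}$ be $x$ with all coordinates of $B_b$ flipped.

A \emph{schedule} is a vector of angles $\sigma\in[0,\pi/4]^m$. It defines the product distribution $\mu_\sigma$ on $\{0,1\}^m$ with $\Pr[e_b=1]=\sin^2\sigma_b$. So angle $0$ gives no noise and angle $\pi/4$ gives a uniform bit. With $y\sim\calD$ and $e\sim\mu_\sigma$ independent, and $x=y\oplus\lift e$, define
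$$
\err(\sigma)=\Pr\big[f(x)\ne f(y)\big]\qquad\text{and}\qquad \piv_b(\sigma)=\Pr\big[f(x)\ne f(x^{(b)})\big].
$$

\begin{observation}\label{obs:derivative}
For all $\sigma$ and $b$, we have $|\partial\,\err(\sigma)/\partial\sigma_b|\le\piv_b(\sigma)$.
\end{observation}

\begin{proof}
The function $\err$ is affine in $\sin^2\sigma_b$. Its slope is the difference between the error probabilities given $e_b=1$ and given $e_b=0$, which is at most $\piv_b(\sigma)$ in absolute value. The derivative of $\sin^2\sigma_b$ is $\sin2\sigma_b\in[0,1]$.
\end{proof}

\subsection{An $r$-Round Algorithm for Testing Juntas}

The algorithm uses the parameters
\begin{gather*}
R=r-2,\qquad m=100k^2,\qquad \rho=\frac{\pi}{4}\big((1-\eta)r\big)^{-3/2},\qquad L=\rho^2k,\qquad K=e^{(1+6\eta)L},\\
\beta=\frac{\eta}{1+\eta},\qquad \tau=\frac1K\left(\frac{\epsilon\eta}{200k^4}\right)^{1/\beta},\qquad Q=\left\lceil\frac{\ln(100k^2)}{\tau}\right\rceil,\qquad S=\lceil 3/\epsilon\rceil,
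\end{gather*}
and the least odd integer $\ell\ge6\ln(100kS)$. Note that $r^{-3/2}/2\le\rho\le1/2$.

Round $i\in[R]$ finds a set $N_i$ of $t_i$ new blocks and freezes them at an angle $\theta_i$. We write $I_i=N_1\cup\dots\cup N_i$ and $I_0=\emptyset$. A second sequence $\phi_i$ records the progress of the blocks not yet found. Set $\phi_1=\theta_1=0$ and $\phi_2=\rho/2$. For $2\le i\le R$, set
\begin{equation}\label{eq:update}
\delta_i=\min\Big\{\tfrac12\sqrt{L/t_i},\ \eta\phi_i\Big\},\qquad
\theta_i=\min\Big\{\phi_i+\delta_i,\ \frac\pi4\Big\},\qquad
\phi_{i+1}=\min\Big\{\phi_i+2\delta_i,\ \frac\pi4\Big\},
\end{equation}
where $L/0=\infty$. The \emph{blind schedule} $\sigma^{i,\phi}$ gives angle $\theta_j$ to the blocks of $N_j$ for each $j<i$, and angle $\phi$ to all other blocks. It is known before round $i$. The \emph{final schedule} is $\sigma^*=\sigma^{R+1,\pi/4}$. Algorithm 1 is given in Figure \ref{fig:alg}.

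\begin{figure}[t]
\hrule\medskip
\noindent\textbf{Algorithm 1: Juntas.}
\begin{itemize}
\item[] \textbf{Stage 0.} Put each $j\in[n]$ into one of $B_1,\dots,B_m$, uniformly and independently.

\item[] \textbf{Stage 1 (rounds $1,\dots,R$).} In round $i$:
\begin{itemize}
\item[1.1.] Run $Q$ independent trials. In each, take a fresh sample $y$, a uniform $\phi\in[0,\pi/4]$, and $e\sim\mu_{\sigma^{i,\phi}}$. Query $x=y\oplus\lift e$ and $x^{(b)}$ for all $b\in[m]$.
\item[1.2.] Let $N_i$ be the set of $b\notin I_{i-1}$ such that $f(x)\ne f(x^{(b)})$ in some trial. For each $b\in N_i$, store one such $x$ as $w^b$.
\item[1.3.] \textsf{Reject} if $|I_i|>k$. Otherwise compute $\theta_i$ and $\phi_{i+1}$.
\end{itemize}

\item[] \textbf{Stage 2 (round $R+1$).} Let $I=I_R$. For $b\in I$ and $v\in\{0,1\}^{B_b}$, let $g_b(v)$ be the value of $f$ on $w^b$ with the coordinates in $B_b$ replaced by $v$.
\begin{itemize}
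\item[2.1.] Run the test of Fact \ref{fact:one} on each $g_b$, $b\in I$. \textsf{Reject} if any run rejects.
\item[2.2.] Take $S$ fresh samples. For each such $y$ and each $b\in I$, let $\hat y_b$ be the majority value of $g_b(v)\oplus g_b(v\oplus y_{B_b})$ over $\ell$ independent uniform $v$. Set $\hat y_b=0$ for $b\notin I$.
\end{itemize}

\item[] \textbf{Stage 3 (round $R+2$).} For each sample $y$ of Step 2.2, draw an independent $e\sim\mu_{\sigma^*}$ and \textsf{Reject} if $f(\lift{e\oplus\hat y})\ne f(y)$. If there is no rejection, \textsf{Accept}.
\end{itemize}
\hrule
\caption{The $r$-round distribution-free tester for $k$-juntas.}\label{fig:alg}
\end{figure}

\begin{observation}\label{obs:cost}
Algorithm 1 uses $r$ rounds. Its query complexity is $O(RQm+kS\ell)\le K\cdot(k/\epsilon)^{O_\eta(1)}$, and $\ln K\le(1+\xi)(\pi^2/16)\,k/r^3$.
\end{observation}

Theorem \ref{thm:upper} follows from this observation and the next two lemmas, which we prove in the rest of the section.

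\begin{lemma}\label{lem:complete}
If $f$ is a $k$-junta, Algorithm 1 accepts with probability at least $0.9$.
\end{lemma}

\begin{lemma}\label{lem:sound}
If $f$ is $\epsilon$-far from $k$-juntas under $\calD$, Algorithm 1 rejects with probability at least $2/3$.
\end{lemma}

\subsection{The Planting Lemma}

The following lemma transfers rare events from a schedule $\sigma$ to a nearby schedule $\omega$. It is the usual change of measure through R\'enyi divergence, with the constant that we need.

\begin{lemma}\label{lem:plant}
Let $\sigma,\omega$ be schedules such that every $b$ satisfies $\omega_b=0$ or $|\omega_b-\sigma_b|\le\eta\sigma_b$. Then every $F:\{0,1\}^m\to[0,1]$ satisfies
$$
\E_{\mu_\omega}[F]\le\Big(e^{2(1+6\eta)\|\omega-\sigma\|_2^2}\cdot\E_{\mu_\sigma}[F]\Big)^\beta .
$$
\end{lemma}

\begin{proof}
If $\sigma_b=0$ then $\omega_b=0$, so the likelihood ratio $Z=d\mu_\omega/d\mu_\sigma$ exists. Under $\mu_\sigma$ it is a product of independent factors $Z_b$. The calculation in Appendix \ref{app} shows that
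\begin{equation}\label{eq:moment}
\E_{\mu_\sigma}\big[Z_b^{1+\eta}\big]\le\exp\big(2\eta(1+6\eta)(\omega_b-\sigma_b)^2\big).
\end{equation}
By H\"older's inequality and $F^{1/\beta}\le F$,
$$
\E_{\mu_\omega}[F]=\E_{\mu_\sigma}[FZ]\le\E_{\mu_\sigma}[F]^{\beta}\cdot\E_{\mu_\sigma}\big[Z^{1+\eta}\big]^{1/(1+\eta)} .
$$
Multiplying (\ref{eq:moment}) over all $b$ and substituting gives the bound.
\end{proof}

\subsection{Analysis of Stage 1}

We first check that $R$ rounds are enough for the angles to reach $\pi/4$.

\begin{lemma}\label{lem:arrive}
If $t_1+\dots+t_R\le k$, then $\phi_{R+1}=\pi/4$.
\end{lemma}

\begin{proof}
Suppose that $\phi_{R+1}<\pi/4$. Then $\phi_{i+1}=\phi_i+2\delta_i$ for all $2\le i\le R$. Each round with $\delta_i=\eta\phi_i$ multiplies the angle by $1+2\eta\ge e^\eta$. The angles are nondecreasing and lie in $[\rho/2,1]$, so there are at most $\eta^{-1}\ln(2/\rho)\le\eta^{-1}\ln(4r^{3/2})$ such rounds.

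Let $U$ consist of the other rounds in $\{2,\dots,R\}$. By (\ref{eq:rlarge}), $|U|\ge(1-\eta)r$. Every $i\in U$ has $t_i\ge1$ and $2\delta_i=\sqrt{L/t_i}$. By convexity of $t^{-1/2}$,
$$
\phi_{R+1}\ge\sum_{i\in U}\sqrt{L/t_i}\ge|U|^{3/2}\sqrt{L/k}=\rho\,|U|^{3/2}\ge\frac\pi4,
$$
which is a contradiction.
\end{proof}

The next lemma is the main step of the analysis.

\begin{lemma}\label{lem:sweep}
Let $f$ be a $k$-junta and fix any partition into blocks. Then Stage 1 never rejects, and with probability at least $0.99$ the final schedule satisfies $\err(\sigma^*)\le\epsilon/100$.
\end{lemma}

\begin{proof}
Call a block \emph{relevant} if it contains a variable on which $f$ depends. There are at most $k$ relevant blocks. Only these can enter a set $N_i$, so Stage 1 does not reject. For every other block, $\piv_b$ is identically zero.

\medskip\noindent\textbf{What the blind strings guarantee.}
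Let $P_{i,b}$ be the average of $\piv_b(\sigma^{i,\phi})$ over $\phi\in[0,\pi/4]$. It is determined by the rounds before $i$. Given those rounds, each trial of round $i$ detects a block $b\notin I_{i-1}$ independently with probability $P_{i,b}$. Take a union bound over rounds and relevant blocks. With probability at least $1-k^2e^{-\tau Q}\ge0.99$,
\begin{equation}\label{eq:good}
P_{i,b}\le\tau\qquad\text{for all $i\in[R]$ and all $b\notin I_i$.}
\end{equation}
Fix an outcome of Stage 1 that satisfies (\ref{eq:good}). All sets and angles are now fixed, and the rest of the argument is deterministic.

\medskip\noindent\textbf{A path of planted schedules.}
Put $N_{R+1}=\emptyset$. For $i\in[R+1]$, let $\omega^i$ give angle $\theta_j$ to the blocks of $N_j$ for each $j\le i$, and angle $\phi_i$ to all other blocks. Then $\omega^1=0$, so $\err(\omega^1)=0$. Also $\omega^{R+1}=\sigma^*$ by Lemma \ref{lem:arrive}. We will show that, for each $i\in[R]$,
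\begin{equation}\label{eq:step}
\err(\omega^{i+1})-\err(\omega^i)\le\frac{k}{\eta\rho}\,(K\tau)^\beta .
\end{equation}
Since $R\le k$ and $\rho\ge k^{-3/2}/2$, summing (\ref{eq:step}) gives
$$
\err(\sigma^*)\le\frac{2k^{7/2}}{\eta}\cdot\frac{\epsilon\eta}{200k^4}\le\frac{\epsilon}{100}.
$$

If $\phi_i=\pi/4$, then $\omega^{i+1}=\omega^i$ and (\ref{eq:step}) is trivial. Otherwise $\phi_i<\phi_{i+1}$, and we follow the straight segment from $\omega^i$ to $\omega^{i+1}$. For $s\in[0,1]$, write
$$
\phi=(1-s)\phi_i+s\phi_{i+1}\qquad\text{and}\qquad\omega(\phi)=(1-s)\omega^i+s\omega^{i+1}.
$$
The schedule $\omega(\phi)$ agrees with the blind schedule $\sigma^{i,\phi}$ outside $N_i\cup N_{i+1}$. On these two sets the blind schedule equals $\phi$, and the differences are as follows.
\begin{itemize}
\item On $N_i$, the angle of $\omega(\phi)$ is $\theta_i$. If $i\ge2$, then $|\theta_i-\phi|\le\delta_i\le\eta\phi$ by (\ref{eq:update}), and $t_i\delta_i^2\le L/4$. If $i=1$, then $\theta_1=0$ and $t_1\phi^2\le k\rho^2/4=L/4$.
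\item On $N_{i+1}$, when $i<R$, the angle is $\phi+s(\theta_{i+1}-\phi_{i+1})$. It exceeds $\phi$ by an amount between $0$ and $s\delta_{i+1}\le s\eta\phi_{i+1}\le\eta\phi$. Also $t_{i+1}\delta_{i+1}^2\le L/4$.
\end{itemize}
Thus the hypothesis of Lemma \ref{lem:plant} holds, and $\|\omega(\phi)-\sigma^{i,\phi}\|_2^2\le L/2$. Apply the lemma to the function $F(e)=\Pr_{y\sim\calD}[f(y\oplus\lift e)\ne f((y\oplus\lift e)^{(b)})]$. We get
$$
\piv_b(\omega(\phi))\le\big(K\cdot\piv_b(\sigma^{i,\phi})\big)^\beta .
$$
For $b\notin I_i$, concavity of $z^\beta$ and (\ref{eq:good}) now give
\begin{equation}\label{eq:integral}
\int_{\phi_i}^{\phi_{i+1}}\piv_b(\omega(\phi))\,d\phi\le\frac\pi4\,(KP_{i,b})^\beta\le(K\tau)^\beta .
\end{equation}

\medskip\noindent\textbf{The error along the segment.}
Blocks in $I_i$ do not move along the segment. We claim that $0\le d\omega_b/d\phi\le1/(\eta\rho)$ for all other blocks. Outside $N_{i+1}$ this derivative is $1$. On $N_{i+1}$ it is $(\theta_{i+1}-\phi_i)/(\phi_{i+1}-\phi_i)$, which equals $1$ if $\phi_{i+1}=\pi/4$. If $\phi_{i+1}<\pi/4$, the numerator is at most $1$ and the denominator is at least $\eta\rho$. Indeed, the denominator is $\rho/2$ for $i=1$, and is $2\delta_i\ge\min\{\sqrt{L/k},2\eta\phi_2\}=\eta\rho$ for $i\ge2$.

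By the chain rule and Observation \ref{obs:derivative},
$$
\err(\omega^{i+1})-\err(\omega^i)\le\frac1{\eta\rho}\sum_{b\notin I_i}\int_{\phi_i}^{\phi_{i+1}}\piv_b(\omega(\phi))\,d\phi .
$$
At most $k$ terms are nonzero, so (\ref{eq:integral}) yields (\ref{eq:step}).
\end{proof}

\subsection{Analysis of Stages 2 and 3}

Step 2.2 is the standard self-correction of linear functions. It reads at most one bit of $y$ from each block.

\begin{lemma}\label{lem:read}
Fix an outcome of Stages 0 and 1 with $|I|\le k$. Suppose each $g_b$, $b\in I$, is at distance less than $1/10$ from a $1$-junta under the uniform distribution. Then there is a map $c:\{0,1\}^n\to\{0,1\}^m$ with the following properties.
\begin{enumerate}
\item For $b\notin I$, $c_b$ is identically $0$. For $b\in I$, either $c_b$ is identically $0$, or there is a $j\in B_b$ such that $c_b(y)=y_j$ for all $y$.
\item With probability at least $0.99$, all $S$ samples of Step 2.2 satisfy $\hat y=c(y)$.
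\end{enumerate}
\end{lemma}

\begin{proof}
For $b\in I$, let $h_b$ be a $1$-junta at distance less than $1/10$ from $g_b$, and put $c_b(y)=h_b(v)\oplus h_b(v\oplus y_{B_b})$. This does not depend on $v$, and it has the stated form. For fixed $y$, both $v$ and $v\oplus y_{B_b}$ are uniform. So each of the $\ell$ values in Step 2.2 equals $c_b(y)$ with probability at least $0.8$. Their majority is wrong with probability at most $e^{-0.18\ell}\le1/(100kS)$. A union bound over samples and blocks proves the second property.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:complete}]
With probability at least $1-\binom k2/m\ge0.99$, no block contains two relevant variables. Assume this, and assume $\err(\sigma^*)\le\epsilon/100$ as in Lemma \ref{lem:sweep}.

Each $b\in I$ then contains exactly one relevant variable $j_b$. The string $w^b$ shows that $g_b$ is not constant, so $g_b(v)$ is $v_{j_b}$ or its negation. Hence Step 2.1 does not reject, and $\hat y_b=y_{j_b}$ always.

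Fix $y$ and let $e\sim\mu_{\sigma^*}$. The strings $\lift{e\oplus\hat y}$ and $y\oplus\lift e$ agree on the relevant variables in blocks of $I$. In both strings the remaining relevant variables are uniform and independent of everything else, because they lie in distinct blocks of angle $\pi/4$. Therefore
\begin{equation}\label{eq:same}
\Pr_{y,e}\big[f(\lift{e\oplus\hat y})\ne f(y)\big]=\err(\sigma^*)\le\epsilon/100 .
\end{equation}
Stage 3 thus rejects with probability at most $S\epsilon/100\le0.04$. The total probability of rejection is at most $0.06$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sound}]
Fix an outcome of Stages 0 and 1 in which the algorithm has not rejected, so that $|I|\le k$. If some $g_b$ is $(1/10)$-far from $1$-juntas, Step 2.1 rejects with probability at least $2/3$.

Otherwise, let $c$ be the map of Lemma \ref{lem:read}. For every fixed $e$, the function $y\mapsto f(\lift{e\oplus c(y)})$ is a $k$-junta. It therefore differs from $f$ with probability at least $\epsilon$ under $\calD$. The probability that $f(\lift{e\oplus c(y)})=f(y)$ for all $S$ independent pairs $(y,e)$ is at most $(1-\epsilon)^S\le e^{-3}$. By Lemma \ref{lem:read}, the algorithm accepts with probability at most $e^{-3}+0.01<1/3$.
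\end{proof}

\section{Lower Bound: Proof of Theorem \ref{thm:lower}}\label{sec:lower}

Let $\eta=\min\{\xi/8,1/20\}$ and $\eta^{-2}\le r\le k$. Put
$$
t=\lfloor k/r\rfloor,\qquad \Delta=\frac{\pi/4-2\eta}{r}\le\eta^2,\qquad \Lambda=(1-2\eta)\,t\Delta^2,\qquad q=\left\lfloor\frac{\eta^2e^\Lambda}{800r}\right\rfloor .
$$
We show that every $r$-round tester has query complexity greater than $q$. This proves the theorem, since
$$
\Lambda\ge(1-2\eta)(1-3\eta)^2\cdot\frac{\pi^2}{16}\cdot\frac k{r^3}-1\ge(1-\xi)\cdot\frac{\pi^2}{16}\cdot\frac k{r^3}-1 .
$$
The case $q=0$ is trivial, so assume $q\ge1$.

We define distributions $\yesd$ and $\nod$ over pairs consisting of a function and a distribution. The function is always a $k$-junta under $\yesd$, and is almost always $(1/3)$-far from $k$-juntas under $\nod$. The main lemma says that they are hard to tell apart.

\begin{lemma}\label{lem:indist}
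Every deterministic $r$-round algorithm $T$ with $q$ samples and at most $q$ queries satisfies
$$
\left|\Pr_{(f,\calD_f)\sim\yesd}[T\text{ accepts}]-\Pr_{(g,\calD_g)\sim\nod}[T\text{ accepts}]\right|\le0.04 .
$$
\end{lemma}

\subsection{The Two Distributions $\yesd$ and $\nod$}

For $i\in[r+1]$, let $\alpha_i=\eta+(i-1)\Delta$ and $p_i=\sin^2\alpha_i$. Then
\begin{equation}\label{eq:top}
p_1<\dots<p_{r+1}=\frac{1-\sin2\eta}{2}\le\frac12-\frac{3\eta}{4}.
\end{equation}
Let $M_0=100q^2$ and $M=\lceil e^{\eta^4n/1000}\rceil$. Note that $M_0\le e^{2k}$. When $n\ge Ck$ and $C$ is large enough in terms of $\eta$, we have
\begin{equation}\label{eq:nlarge}
M\ge\max\big\{M_0,\ 1000,\ 20(n+2^k)\big\}\qquad\text{and}\qquad M^2e^{-\eta^4n/128}\le0.001 .
\end{equation}

Both distributions are built from the following independent random objects:
\begin{enumerate}
\item uniform points $y^1,\dots,y^M\in\{0,1\}^n$ and uniform labels $\lambda_1,\dots,\lambda_M\in\{0,1\}$;
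\item lists $J_1,\dots,J_r$, each consisting of $t$ independent uniform elements of $[n]$.
\end{enumerate}
Let $d(x,y)$ be the fraction of coordinates on which $x$ and $y$ differ. Let $d_i(x,y)$ be the fraction of entries $j$ of $J_i$ with $x_j\ne y_j$. For $i\le r$, we say $x$ \emph{passes check $i$ at $y$} if $d_i(x,y)\le p_i$. It \emph{passes check $r+1$ at $y$} if $d(x,y)\le p_{r+1}$.

\medskip\noindent\textbf{The distribution $\yesd$.}
Set $f(x)=1$ if and only if there is an $a\le M_0$ with $\lambda_a=1$ such that $x$ passes checks $1,\dots,r$ at $y^a$. A draw from $\calD_f$ is $y^a$ for a uniform $a\in[M_0]$. The function $f$ depends on at most $rt\le k$ variables.

\medskip\noindent\textbf{The distribution $\nod$.}
Set $g(x)=1$ if and only if there is an $a\le M$ with $\lambda_a=1$ such that $x$ passes checks $1,\dots,r+1$ at $y^a$. A draw from $\calD_g$ is $y^a$ for a uniform $a\in[M]$.

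\medskip
Call $x$ and $y$ \emph{near} if $d(x,y)\le1/2-\eta/4$. By (\ref{eq:top}), a string that passes check $r+1$ at $y$ is near $y$. Let $E_0$ be the event that $d(y^a,y^{a'})<1/2-\eta^2/16$ for some $a\ne a'$ in $[M]$. By (\ref{eq:kl}) and (\ref{eq:nlarge}), $\Pr[E_0]\le M^2e^{-\eta^4n/128}\le0.001$.

\begin{lemma}\label{lem:few}
If $E_0$ does not occur, then no two of $y^1,\dots,y^M$ are near, and every string is near at most $8/\eta^2$ of them.
\end{lemma}

\begin{proof}
The first part is immediate. For the second, view strings as unit vectors in $\{\pm n^{-1/2}\}^n$, so that the inner product of $x$ and $y$ is $1-2d(x,y)$. Suppose $x$ is near $s\ge1$ of the points, and let $z$ be their sum. Then $s\eta/2\le x\cdot z\le\|z\|_2$ and $\|z\|_2^2\le s+s^2\eta^2/8$. Hence $s\le8/\eta^2$.
\end{proof}

\begin{lemma}\label{lem:far}
Let $\fC$ be a class with $\ln|\fC|\le M/20$. With probability at least $0.99$ over $(g,\calD_g)\sim\nod$, the function $g$ is $(1/3)$-far from $\fC$ under $\calD_g$. This applies to the class of $k$-juntas.
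\end{lemma}

\begin{proof}
Outside $E_0$ no two points are near, so $g(y^a)=\lambda_a$ for all $a$. The labels are independent of the points. Thus a fixed $h\in\fC$ has $h(y^a)\ne\lambda_a$ for fewer than $M/3$ indices $a$ with probability at most $e^{-M/18}$. The total failure probability is at most $0.001+e^{M/20-M/18}\le0.01$. There are at most $2^{n+2^k}$ $k$-juntas, so the last statement follows from (\ref{eq:nlarge}).
\end{proof}

\subsection{Simulating $T$ with No Access to the Black-Box Oracle}

From $T$ we derive an algorithm $T'$ that is given $(y^a,\lambda_a)$ for $a\le q$ and the lists $J_1,\dots,J_r$, but has no oracle. It runs $T$ with these $q$ pairs as the samples, and returns the output of $T$. It answers a query $x$ made in round $i$ with
$$
A_i(x)=\begin{cases}1&\text{if $x$ passes checks $1,\dots,i$ at $y^a$ for some $a\le q$ with $\lambda_a=1$,}\\ 0&\text{otherwise.}\end{cases}
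$$
The behavior of $T'$ does not depend on whether we are in the case $\yesd$ or $\nod$. Induction on $i$ gives the following.

\begin{observation}\label{obs:indep}
In the simulation, the queries of round $i$ are determined by $(y^a,\lambda_a)_{a\le q}$ and $J_1,\dots,J_{i-1}$. In particular, they are independent of $J_i,\dots,J_r$ and of the points $y^a$ with $a>q$.
\end{observation}

The next lemma bounds the chance that ignoring the later checks makes a difference.

\begin{lemma}\label{lem:twochecks}
Fix strings $x,y$ and indices $1\le i<j\le r+1$. Over the choice of $J_i,\dots,J_r$, the probability that $x$ passes check $i$ and fails check $j$ at $y$ is at most $e^{-\Lambda}$.
\end{lemma}

\begin{proof}
Let $\gamma=d(x,y)$, $u=p_i$ and $v=p_{i+1}$. Let $\gamma'$ be the point of $[u,v]$ closest to $\gamma$. The variables $d_i(x,y),\dots,d_r(x,y)$ are independent, and each is an average of $t$ independent bits with mean $\gamma$.

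If $j\le r$, the event requires $d_i(x,y)\le u$ and $d_j(x,y)\ge v$. If $j=r+1$, it requires $d_i(x,y)\le u$ and $\gamma>v$. Binomial tails are monotone in $\gamma$, so in every case the probability is at most
$$
\exp\big(-t\,[\KL(u\|\gamma')+\KL(v\|\gamma')]\big).
$$
On $[u,v]$ we have $z(1-z)\le v(1-v)$. So by (\ref{eq:kl}), the sum in brackets is at least
$$
\frac{(\gamma'-u)^2+(v-\gamma')^2}{2v(1-v)}\ge\frac{(v-u)^2}{4v(1-v)}
=\sin^2\!\Delta\cdot\frac{\sin^2(2\alpha_{i+1}-\Delta)}{\sin^2(2\alpha_{i+1})}
\ge\sin^2\!\Delta\cdot\Big(1-\frac{\Delta}{2\eta}\Big)^2 .
$$
Since $\Delta\le\eta^2$, this is at least $(1-2\eta)\Delta^2=\Lambda/t$.
\end{proof}

\subsection{Algorithms $T'$ versus $T$}

By a \emph{round-$i$ string} we mean a query made in round $i$ of the simulation, or, when $i=1$, one of the samples $y^1,\dots,y^q$. There are at most $2q$ of these over all rounds. Besides $E_0$, we consider three bad events.
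\begin{itemize}
\item[] Event $E_1$: For some $i$, a round-$i$ string is near a point $y^a$ with $q<a\le M$.
\item[] Event $E_2$: For some $i$, a round-$i$ string passes check $i$ at a point $y^a$ with $a\le M_0$, but is not near $y^a$.
\item[] Event $E_3$: For some $i$, a query of round $i$ is near a point $y^a$ with $a\le q$, passes check $i$ at $y^a$, and fails a later check at $y^a$.
\end{itemize}

\begin{lemma}\label{lem:bad}
$\Pr[E_0\cup E_1\cup E_2\cup E_3]\le0.013$.
\end{lemma}

\begin{proof}
We already have $\Pr[E_0]\le0.001$. By Observation \ref{obs:indep}, the points $y^a$ with $a>q$ are uniform and independent of the simulation. So (\ref{eq:kl}) and (\ref{eq:nlarge}) give $\Pr[E_1]\le2qMe^{-\eta^2n/8}\le0.001$.

For the other two events, consider round $i$ and condition on all points, all labels, and $J_1,\dots,J_{i-1}$. This fixes the round-$i$ strings and leaves $J_i,\dots,J_r$ uniform.

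If $x$ is not near $y^a$, then $d(x,y^a)\ge p_i+\eta/2$ by (\ref{eq:top}). So $x$ passes check $i$ at $y^a$ with probability at most $e^{-\eta^2t/2}$. Summing over all rounds, and using $q\le e^\Lambda/800$ and $\Lambda\le\eta^4t$, we get
$$
\Pr[E_2]\le2qM_0\,e^{-\eta^2t/2}\le200\cdot800^{-3}\cdot e^{3\eta^4t-\eta^2t/2}\le0.001 .
$$

The event $E_0$ depends only on the points. When it does not occur, each query is near at most $8/\eta^2$ points, by Lemma \ref{lem:few}. Apply Lemma \ref{lem:twochecks} to each such pair and each of the at most $r$ later checks. This gives
$$
\Pr[E_3\setminus E_0]\le q\cdot\frac{8}{\eta^2}\cdot re^{-\Lambda}\le0.01 .\qedhere
$$
\end{proof}

\begin{lemma}\label{lem:agree}
Suppose none of $E_0,\dots,E_3$ occurs. Then $f(y^a)=g(y^a)=\lambda_a$ for all $a\le q$, and $f(x)=g(x)=A_i(x)$ for every $i$ and every query $x$ of round $i$ of the simulation.
\end{lemma}

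\begin{proof}
Let $a\le q$. If $\lambda_a=1$, then $y^a$ passes all checks at itself, so $f(y^a)=g(y^a)=1$. Suppose $\lambda_a=0$. By Lemma \ref{lem:few}, $y^a$ is near no other point. It therefore fails check $r+1$ at every other point, so $g(y^a)=0$. Since $E_2$ does not occur, it also fails check $1$ at every other point of index at most $M_0$, so $f(y^a)=0$.

Now let $x$ be a query of round $i$. Suppose $A_i(x)=1$, with witness $y^a$. Since $E_2$ does not occur, $x$ is near $y^a$. Since $E_3$ does not occur, $x$ passes all later checks at $y^a$. Hence $f(x)=g(x)=1$.

Conversely, suppose $f(x)=1$ or $g(x)=1$, with witness $y^a$. Then $x$ is near $y^a$: for $f$ because $E_2$ does not occur, and for $g$ because of check $r+1$. Since $E_1$ does not occur, $a\le q$. Hence $A_i(x)=1$.
\end{proof}

\subsection{Putting All Pieces Together}

\begin{proof}[Proof of Lemma \ref{lem:indist}]
In either case, the samples of $T$ are given by $q$ independent uniform indices from a set of size at least $M_0$. These indices are distinct with probability at least $1-q^2/(2M_0)=0.995$. The pairs $(y^a,\lambda_a)$ are independent and identically distributed. So, conditioned on distinctness, we may take the indices to be $1,\dots,q$.

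Suppose no bad event occurs. By Lemma \ref{lem:agree} and induction on the rounds, $T$ then receives the same samples and the same answers as in the simulation. By Lemma \ref{lem:bad}, the acceptance probability of $T$ is within $0.005+0.013<0.02$ of that of $T'$. This holds under both $\yesd$ and $\nod$, and $T'$ has the same acceptance probability in the two cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Suppose an $r$-round tester has query complexity at most $q$. It accepts with probability at least $2/3$ under $\yesd$. By Lemma \ref{lem:far}, it accepts with probability at most $1/3+0.01$ under $\nod$. Some fixing of its randomness then gives a deterministic algorithm whose two acceptance probabilities differ by more than $0.3$. This contradicts Lemma \ref{lem:indist}.
\end{proof}

\section{Extending the Upper Bound to Subclasses of Juntas}\label{sec:upperext}

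We replace Stage 3 by a search for a consistent member of the class, following the method of testing by implicit learning \cite{DLM07,Bsh20}.

\begin{proof}[Proof of Theorem \ref{thm:upperext}]
Run Stages 0, 1 and 2 with $S=\lceil8\epsilon^{-1}\ln(100|\fC_k|)\rceil$ and the corresponding value of $\ell$. For $h\in\fC_k$, let $h(\hat y)$ be the value of $h$ on the bits $(\hat y_b)_{b\in I}$, listed in order and padded with zeros. Accept if and only if some $h\in\fC_k$ has $h(\hat y)\ne f(y)$ on at most $\epsilon S/2$ of the $S$ samples. Since $|\fC_k|\le2^{2^k}$, we have $\ell=O(k+\log(1/\epsilon))$, and the query bound follows.

Let $f\in\fC$. As in the proof of Lemma \ref{lem:complete}, with probability at least $0.98$ no block contains two relevant variables and (\ref{eq:same}) holds. By averaging, some fixed $e$ satisfies $\Pr_y[f(\lift{e\oplus\hat y})\ne f(y)]\le\epsilon/100$. The map $\hat y\mapsto f(\lift{e\oplus\hat y})$ is obtained from $f$ by fixing, negating and renaming variables, so it is computed by some $h\in\fC_k$. By Markov's inequality, this $h$ errs on more than $\epsilon S/2$ samples with probability at most $0.02$.

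Let $f$ be $\epsilon$-far from $\fC$. As in the proof of Lemma \ref{lem:sound}, we may assume that Lemma \ref{lem:read} applies. For each $h\in\fC_k$, the function $y\mapsto h(c(y))$ is obtained from $h$ by fixing and renaming variables, so it belongs to $\fC$. It errs on at most $\epsilon S/2$ samples with probability at most $e^{-\epsilon S/8}\le1/(100|\fC_k|)$. By a union bound and Lemma \ref{lem:read}, the algorithm accepts with probability at most $0.02$.

Decision trees, formulas and branching programs of size at most $s$ form closed classes of $k$-juntas with $k=O(s)$ and $\log|\fC_k|=O(s\log s)$. Taking $r=\Theta((s/\log s)^{1/3})$ proves the last statement.
\end{proof}

\section{Extending the Lower Bound to Larger Classes}\label{sec:lowerext}

\begin{proof}[Proof of Theorem \ref{thm:lowerext}]
If $C$ is large enough in terms of $\eta$ and $n\ge Ck$, then $e^{n/C}\le M/20$. So Lemma \ref{lem:far} applies to $\fC$. Every function drawn from $\yesd$ is a $k$-junta, and Lemma \ref{lem:indist} does not involve $\fC$. The proof of Theorem \ref{thm:lower} therefore goes through unchanged.
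\end{proof}

For example, when $n/k$ is at least a large enough constant, one may take $\fC$ to be the decision trees of depth $k$, or the juntas on a small constant fraction of all $n$ variables.

\appendix

\section{Proof of Inequality (\ref{eq:moment})}\label{app}

Write $a=\omega_b$ and $c=\sigma_b$. If $c=0$, then $Z_b=1$ and there is nothing to prove. So let $c>0$, $u=\sin^2a$ and $p=\sin^2c\le1/2$. The variable $Z_b$ equals $u/p$ with probability $p$, and $(1-u)/(1-p)$ otherwise.

If $a=0$, then $\E[Z_b^{1+\eta}]=(1-p)^{-\eta}\le e^{2\eta p}\le e^{2\eta c^2}$, as required.

Now let $|a-c|\le\eta c$. We have $u/p\ge(1-\eta)^2$ and $(1-u)/(1-p)\ge1-2|a-c|$, so $Z_b\ge1-2\eta$. For $z\ge1-2\eta$, Taylor's theorem gives
$$
z^{1+\eta}\le1+(1+\eta)(z-1)+\frac{\eta(1+\eta)}{2(1-2\eta)}(z-1)^2 .
$$
Moreover, $\E[Z_b]=1$ and
$$
\E\big[(Z_b-1)^2\big]=\frac{(u-p)^2}{p(1-p)}=\frac{4\sin^2(a-c)\sin^2(a+c)}{\sin^2(2c)}\le4(1+\eta/2)^2(a-c)^2 .
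$$
The last step uses $\sin(a+c)\le\max\{1,(a+c)/(2c)\}\cdot\sin(2c)$, which holds because sine is increasing and concave on $[0,\pi/2]$. Finally, $(1+\eta)(1+\eta/2)^2\le(1+6\eta)(1-2\eta)$ for $\eta\le1/20$. Hence
$$
\E\big[Z_b^{1+\eta}\big]\le1+2\eta(1+6\eta)(a-c)^2\le\exp\big(2\eta(1+6\eta)(a-c)^2\big).
$$

\end{document}
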